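\documentclass{article}

\usepackage{hyperref}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\DeclareMathOperator\elem{E}
\DeclareMathOperator\slin{SL}
\DeclareMathOperator\Spec{Spec}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}

\title{Property (T) for locally isotropic elementary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A reductive group scheme has an elementary subgroup as soon as its isotropic rank is at least \(2\) locally in Zariski topology, even if it has no proper parabolic subgroups. We show that over finitely generated commutative rings all these elementary subgroups have Kazhdan's property (T). The proof uses the cosheaf decomposition of elementary pro-groups with a control on the size of parameters. In particular, the result applies to the elementary group of any finitely generated projective module of rank at least \(3\).
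\end{abstract}

\section{Introduction}

Throughout the text \(K\) is a finitely generated unital commutative ring and \(G\) is a reductive group scheme over \(K\) of \textit{local isotropic rank at least \(2\)}. This means that for each maximal ideal \(\mathfrak m\) every non-trivial semisimple normal subgroup of \(G_{K_{\mathfrak m}}\) contains a split torus of rank \(2\). Typical examples are \(\slin(P)\) for a projective module \(P\) of rank at least \(3\) and the spinor groups of non-degenerate quadratic modules of rank at least \(5\) and local Witt index at least \(2\). The group \(G(K)\) has a normal \textit{elementary subgroup} \(\elem_G(K)\). It was constructed by Petrov and Stavrova \cite{petrov-stavrova} in the presence of a strictly proper parabolic subgroup and by Voronetsky \cite{iso-elem} in general.

Kazhdan \cite{kazhdan} proved that lattices in simple groups of rank at least \(2\) over local fields have property (T). It is natural to ask whether the same holds with arbitrary finitely generated rings instead of rings of integers. For \(\elem_n(K)\), \(n \geq 3\), this is the theorem of Shalom and Vaserstein \cite{algebraization, vaserstein}. Ershov and Jaikin-Zapirain \cite{ej} removed the commutativity, and Mimura \cite{mimura} found another proof. The most general result known to us is due to Ershov, Jaikin-Zapirain, and Kassabov \cite{ejk}. It covers all elementary Chevalley groups of rank at least \(2\) and several families of their twisted forms. All these works use a root grading of the group over \(K\) itself. Such a grading may not exist: if \(P\) is the tangent module over \(\Z[x_0, \ldots, x_4] / (x_0^2 + \ldots + x_4^2 - 1)\), then \(\slin(P)\) has no proper parabolic subgroups, because the tangent bundle of \(S^4\) has no proper non-zero subbundles. We settle the question for all \(G\). As far as we know, it was also open for globally isotropic groups with an arbitrary anisotropic kernel.

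We start from the idea of \cite{cosheaves}. Root subgroups exist over suitable localizations \(K_s\), but property (T) does not descend from \(G(K_s)\) to \(G(K)\). So we pass to the colocalization \(\ldots \subseteq s^2 K \subseteq s K\). The root elements with parameters in these ideals lie in \(G(K)\) and generate a pro-group. The localized group acts on this pro-group, and such pro-groups for different \(s\) are glued by partitions of unity as a cosheaf.

The difficulty is that the pieces themselves need not have property (T). Elementary groups over rings without identity may have infinite nilpotent quotients, see \cite{ozawa-rng} for a discussion and for a weak substitute of (T) in large rank. Our solution is to count the size of the coefficients. A partition of unity subordinate to the \(n\)-th powers of a covering has degree and logarithmic height \(O(n)\). So it suffices to control the root elements with parameters in a ``tempered'' part of the colocalization, and for them a relative form of property (T) does hold.

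Our results are as follows:
\begin{itemize}
\item The group \(\elem_G(K)\) is generated by finitely many local root subgroups, and all conjugates of their elements have bounded length with respect to them (theorem \ref{normality}). This is a quantitative form of the normality theorem from \cite{iso-elem}, in the spirit of the universal localization \cite{stepanov}.
\item Every cocycle of \(\elem_G(K)\) with coefficients in a unitary representation is bounded on the local root subgroups (theorem \ref{root-bound}).
\item Any countable group with these two properties has property (T) (theorem \ref{criterion}). This criterion needs neither a root grading nor bounded generation.
\item Hence \(\elem_G(K)\) has property (T) (theorem \ref{main}). We do not estimate its Kazhdan constants.
\end{itemize}

\section{Isotropic reductive groups}

Commutators are \([g, h] = g h g^{-1} h^{-1}\). Root systems may be non-reduced, and a root \(\alpha\) is \textit{ultrashort} if \(2 \alpha\) is also a root. Factors indexed by non-roots are always omitted.

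A \textit{chart} is an element \(s \in K\) together with an isotropic pinning of \(G\) over \(K_s\) of rank at least \(2\) in the sense of \cite[\S2.2]{iso-st}. Such pinnings exist over all \(K_{\mathfrak m}\) and are given by finitely many data, so \(\Spec(K)\) is covered by finitely many charts. We need only the following facts, see \cite[\S2]{iso-st} and \cite{petrov-stavrova}.

A chart determines a root system \(\Phi\), and all its components have rank at least \(2\). The root spaces \(\g_\alpha\) in the Lie algebra of \(G_{K_s}\) are free. We choose their bases and write \(\g_\alpha = V_\alpha \otimes_K K_s\) for free \(K\)-modules \(V_\alpha\). There are morphisms of \(K_s\)-schemes \(x_\alpha \colon \g_\alpha \to G_{K_s}\) such that \(x_\alpha(0) = 1\), the differential of \(x_\alpha\) at zero is the inclusion, and
\begin{itemize}
\item \(x_\alpha(u)\, x_\alpha(v) = x_\alpha(u + v)\, x_{2 \alpha}(q_\alpha(u, v))\) for a bilinear map \(q_\alpha\), and the images of \(x_\alpha\) and \(x_{2 \alpha}\) commute;
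\item if \(\beta\) and \(\gamma\) are linearly independent, then
\[[x_\beta(u), x_\gamma(v)] = \prod_{i, j > 0} x_{i \beta + j \gamma}(f_{ij}(u, v)),\]
where \(f_{ij}\) is polynomial and homogeneous of degree \(i\) in \(u\) and of degree \(j\) in \(v\);
\item if \(\beta\) is not ultrashort, then some element \(w = x_{-\beta}(a)\, x_\beta(e)\, x_{-\beta}(c)\) permutes the root spaces according to the reflection in \(\beta\).
\end{itemize}
Differentiating the commutator formula we see that \(f_{i1}(u, -) \colon \g_\gamma \to \g_{\gamma + i \beta}\) are the components of the adjoint action of \(x_\beta(u)\).

For a \(K_s\)-algebra \(R\) let \(\elem(R) \leq G(R)\) be generated by all \(x_\alpha(V_\alpha \otimes_K R)\). By the theorem of Petrov and Stavrova \cite[theorem 1]{petrov-stavrova}, this subgroup is normal and does not depend on the pinning of rank at least \(2\) over \(R\).

\begin{lemma} \label{weyl}
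Let \(\alpha\) and \(\beta\) be linearly independent roots such that \(\beta\) is not ultrashort, \(\alpha + \beta \notin \Phi\), and \(k = \langle \alpha, \beta^\vee \rangle > 0\). Put \(\gamma = \alpha - k \beta\). Then \(f_{k1}(e, -) \colon \g_\gamma \to \g_\alpha\) is bijective for some \(e \in \g_\beta\). If \(k = 1\), then its inverse is \(f_{11}(e', -)\) for some \(e' \in \g_{-\beta}\).
\end{lemma}
\begin{proof}
Take \(w = x_{-\beta}(a)\, x_\beta(e)\, x_{-\beta}(c)\) as above. It acts on \(\bigoplus_{i = 0}^k \g_{\gamma + i \beta}\) and maps \(\g_\gamma\) onto \(\g_\alpha\). The factor \(x_{-\beta}(c)\) fixes every \(v \in \g_\gamma\), and \(x_{-\beta}(a)\) does not change \(\g_\alpha\)-components. Thus \(wv = f_{k1}(e, v)\). If \(k = 1\), then the \(\g_\gamma\)-component of \(wv\) is \(v + f_{11}(a, f_{11}(e, v))\). It vanishes, so we take \(e' = -a\).
\end{proof}

The next lemma is a version of the dilation principle from \cite{petrov-stavrova}.

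\begin{lemma} \label{dilation}
Let \(R\) be a \(K_s\)-algebra, \(h(Z) \in \elem(R[Z])\), and \(h(0) = 1\). Then for some \(M \geq 1\) the element \(h(Z^M)\) is a product of elements \(x_\alpha(Z p)\) with \(p \in V_\alpha \otimes_K R[Z]\).
\end{lemma}
\begin{proof}
Denote by \(E_m\) the group generated by all \(x_\alpha(Z^m p)\). Since \(x_\alpha(p)\) lies in \(x_\alpha(p(0))\, E_1\), the element \(h(Z^M)\) is a product of conjugates of elements of \(E_M\) by elements of \(\elem(R)\) independent of \(M\). So it suffices to check that any \(x_\delta(c)\) conjugates \(E_{4m}\) into \(E_m\). Let \(E'_m \leq E_m\) be generated by the \(x_\alpha(Z^m p)\) with \(\alpha \notin \mathbb R \delta\). By the commutator formula \(x_\delta(c)\) conjugates \(E'_m\) into \(E_m\). It remains to show that \(x_\alpha(Z^{4m} p) \in E'_m\) for \(\alpha \in \mathbb R \delta\).

We may assume that this is known for \(2 \alpha\). Among the roots outside \(\mathbb R \alpha\) choose a root \(\beta\) forming the smallest angle with \(\alpha\), and take it not ultrashort. Then lemma \ref{weyl} applies with \(1 \leq k \leq 3\). Let \(p' = f_{k1}(e, -)^{-1}(p)\). The commutator
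\[\bigl[x_\beta(Z^m e), x_\gamma(Z^{(4 - k) m} p')\bigr] \in E'_m\]
is the product of \(x_\alpha(Z^{4m} p)\), an element \(x_{2 \alpha}(Z^{8m} p'')\), and generators of \(E'_m\) in some order.
\end{proof}

\section{Elementary pro-groups}

Denote by \(G(K, \mathfrak a)\) the kernel of \(G(K) \to G(K / \mathfrak a)\). Embed \(G\) into an affine space so that the identity is the origin. Since \(K\) is Noetherian, for any \(\sigma \in K\) we may fix \(c\) such that \(\sigma^c K \to K_\sigma\) is injective. Then the normal subgroup \(G^\sigma = G(K, \sigma^c K)\) embeds into \(G(K_\sigma)\). Its image consists of all points with coordinates in \(\sigma^c K\), because the equations of \(G\) have no constant terms.

Fix charts \(s_1, \ldots, s_r\) generating the unit ideal. We consider their root systems \(\Phi_1, \ldots, \Phi_r\) as disjoint. Take a sufficiently large integer \(N_0\). Then for \(\alpha \in \Phi_i\) the coordinates of \(x_\alpha(s_i^{N_0} v)\) are polynomials in \(v \in V_\alpha\) with coefficients in \(s_i^c K\) and without constant terms. So we may consider \(x_\alpha(s_i^{N_0} v)\) as an element of \(G^{s_i} \leq G(K)\). It lies in \(G(K, \mathfrak a)\) if \(v \in \mathfrak a V_\alpha\). Identities between such elements of one chart may be checked in \(G(K_{s_i})\). In particular, for large \(N_0\) and all \(n \geq N_0\) the sets
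\[U_\alpha(n) = x_\alpha(s_i^n V_\alpha)\, x_{2 \alpha}(s_i^n V_{2 \alpha})\]
are subgroups. The groups \(\langle U_\alpha(n) \mid \alpha \in \Phi_i \rangle\) for \(n \to \infty\) form the \textit{elementary pro-group} of the chart.

The following lemma expresses two facts by polynomial formulas: \(G\) acts on these pro-groups, and they agree on the intersections of charts.

\begin{lemma} \label{transition}
There are positive integers \(M\) and \(N \geq N_0\) with the following property. For all \(i\), \(j\), and \(\alpha \in \Phi_i\) there are roots \(\beta_1, \ldots, \beta_l \in \Phi_j\) and morphisms of \(K\)-schemes \(p_k \colon G \times V_\alpha \times \mathbb A^1 \to V_{\beta_k}\) such that
\[g\, x_\alpha\bigl((s_i s_j)^{MN} z^M v\bigr)\, g^{-1} = \prod_{k = 1}^l x_{\beta_k}\bigl(s_j^{N_0} z\, p_k(g, v, z)\bigr)\]
in \(G(K)\) for all \(g \in G(K)\), \(v \in V_\alpha\), \(z \in K\).
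\end{lemma}
\begin{proof}
Let \(\sigma = s_i s_j\). Let \(R\) be the coordinate ring of \(G \times V_\alpha\) over \(K_\sigma\) and \((g, v)\) be the tautological \(R\)-point. By the theorem of Petrov and Stavrova, \(g\, x_\alpha(Z v)\, g^{-1}\) lies in the group \(\elem(R[Z])\) constructed by the \(j\)-th chart. By lemma \ref{dilation},
\[g\, x_\alpha(Z^M v)\, g^{-1} = \prod_k x_{\beta_k}\bigl(Z\, \widetilde p_k(g, v, Z)\bigr)\]
for some \(M\), and we may take it common for all \(i\), \(j\), \(\alpha\). Substitute \(Z = \sigma^N z\). For large \(N\) this clears the denominators of \(\widetilde p_k\) and makes all parameters divisible by any prescribed power of \(\sigma\). We get the required formula in \(G(K_\sigma)\) with both sides in \(G^\sigma\), so it holds in \(G(K)\).
\end{proof}

Let \(N_1 = MN\). We call \(U_\alpha = U_\alpha(N_1)\) the \textit{local root subgroups}. Put \(S_n = \bigcup_\alpha U_\alpha(n)\) and \(S = S_{N_1}\), where \(\alpha\) runs over all \(\Phi_i\). Following \cite{iso-elem}, the \textit{elementary subgroup} is
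\[\elem_G(K) = \langle S \rangle.\]
If \(G\) has a pinning of rank at least \(2\) over \(K\), then for the single chart \(s = 1\) this is the usual \(\elem(K)\).

Now we apply the partition of unity as in \cite{cosheaves}. For any \(n \geq 0\) choose \(r_{jn} \in K\) with \(\sum_j r_{jn} s_j^{N_1 + Mn} = 1\). If \(\alpha \in \Phi_i\), \(v \in V_\alpha\), and \(\tau \in K\), then
\[s_i^{N_1} \tau^M v = \sum_j (s_i s_j)^{N_1} (\tau s_j^n)^M r_{jn} v.\]
By the addition formula and lemma \ref{transition}, for any \(g \in G(K)\) we obtain
\[g\, x_\alpha(s_i^{N_1} \tau^M v)\, g^{-1} \in \prod_{j, k} x_{\beta_{jk}}\bigl(s_j^{N_0 + n} \tau\, p_{jk}(g, r_{jn} v, \tau s_j^n)\bigr) \cdot g U_{2 \alpha} g^{-1}. \tag{*}\label{cosheaf}\]
Here the roots \(\beta_{jk} \in \Phi_j\) and the morphisms \(p_{jk}\) depend only on \(\alpha\).

\begin{theorem} \label{normality}
There is \(L\) such that \(g S g^{-1} \subseteq S_n^L\) for all \(g \in G(K)\) and \(n \geq N_1\), where \(S_n^L\) is the set of products of \(L\) elements of \(S_n\). The group \(\elem_G(K)\) is normal in \(G(K)\) and does not depend on the choices made.
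\end{theorem}
\begin{proof}
The first claim follows from (\ref{cosheaf}) with \(\tau = 1\), applied first to the roots that are not ultrashort and then to the remaining ones. Hence \(\elem_G(K)\) is normal and is generated by \(S_n\) for every \(n \geq N_1\). In order to compare two coverings apply lemma \ref{transition} to their union and use (\ref{cosheaf}) with \(j\) running over only one of them.
\end{proof}

\section{Almost invariant vectors}

In this section we prove a relative property (T) over a free ring without identity. The subgroup \(K^2 \leq \elem_2(K) \ltimes K^2\) is treated in \cite{shalom-bg, kassabov} by the study of almost invariant measures on its dual. We use the same measures, but the conclusion concerns only a subset, as in \cite{cornulier}.

Let \(B\) be the ideal of \(\Z[y_1, \ldots, y_m]\) generated by the variables. A \textit{character} is an additive map \(\psi \colon B \to \mathbb R / \Z\). We write \(|t|\) for the distance from \(t \in \mathbb R / \Z\) to \(0\), and \(\psi p\) for the character \(a \mapsto \psi(pa)\). Fix \(\theta \geq 2\) and put
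\[\ell(\psi) = \min\{\deg w \mid w \in B \text{ is a monomial and } |\psi(w)| > \theta^{-\deg w}\},\]
where \(\min \varnothing = \infty\). Choose an even integer \(R \geq 10 (2 \theta^4 + 1)\) and consider the random polynomial
\[p = \sum_{i = 1}^m \sum_{j = 1}^4 (c_{ij} - c'_{ij})\, y_i^j,\]
where all \(c_{ij}\) and \(c'_{ij}\) are independent and uniformly distributed on \(\{1, \ldots, R\}\).

\begin{lemma} \label{random}
There is \(d_0\) such that for all characters \(\varphi\) and \(\psi\)
\begin{itemize}
\item if \(d_0 < \ell(\psi) < \infty\), then \(\ell(\varphi + \psi p) < \ell(\psi)\) with probability at least \(\frac 9{10}\);
\item if \(d_0 < \ell(\varphi) < \infty\), then \(\ell(\varphi + \psi p) \leq \ell(\varphi)\) with probability at least \(\frac 25\).
\end{itemize}
\end{lemma}
\begin{proof}
Let \(d = \ell(\psi) > 4m\), let \(w\) be a monomial of degree \(d\) with \(|\psi(w)| > \theta^{-d}\), and put \(t = \psi(w)\), \(\tau = \theta^{4 - d}\). We have \(w = y^4 w_0\) for some variable \(y\) and a monomial \(w_0 \in B\). Since \(\varphi\) is arbitrary, we may condition on the other coefficients and assume that \(p = \sum_{j = 1}^4 c_j y^j\) with independent uniform \(c_j \in \{1, \ldots, R\}\). For \(1 \leq i \leq 4\) let
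\[T_i = (\varphi + \psi p)(y^{4 - i} w_0) = \varphi(y^{4 - i} w_0) + \sum_{j = 1}^4 c_j\, \psi(y^{4 - i + j} w_0).\]
Here the coefficient of \(c_i\) is \(t\). The coefficients of \(c_j\) for \(j < i\) have absolute value at most \(\tau\) by the minimality of \(d\). Call the tuple \((c_j)\) bad if \(|T_i| \leq \tau\) for all \(i\). Otherwise \(\ell(\varphi + \psi p) < d\), so we have to count the bad tuples.

Suppose that \(|t| \leq \frac 1{2R}\). If two bad tuples differ only in \(c_1\) by \(h\), then \(|h|\, |t| = |ht| \leq 2 \tau < 2 \theta^4 |t|\). So the proportion of bad tuples is at most \((2 \theta^4 + 1) / R \leq \frac 1{10}\).

Suppose that \(|t| > \frac 1{2R}\). For large \(d_0\) we have \((2 + 3R) \tau < \frac 1{2R}\). Comparing the values of \(T_i\) we see that two bad tuples with the same \(c_{i + 1}, \ldots, c_4\) cannot have consecutive values of \(c_i\). So the proportion of bad tuples is at most \(2^{-4}\). This proves the first claim.

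For the second one let \(d = \ell(\varphi)\), \(\tau = \theta^{-d}\), and let \(t = \varphi(w)\) satisfy \(|t| > \tau\) for a monomial \(w\) of degree \(d\). The random variable \(\eta = \psi(pw)\) is a difference of two independent identically distributed ones. Hence it is symmetric and \(\mathbb E \cos 2 \pi \eta \geq 0\). We have to show that \(|t + \eta| \leq \tau\) with probability at most \(\frac 35\). If both \(|t + \eta| \leq \tau\) and \(|t - \eta| \leq \tau\), then \(|2t| \leq 2 \tau\), and so \(|t - \frac 12| \leq \tau\). Thus for \(|t - \frac 12| > \tau\) the probability is at most \(\frac 12\) by symmetry. For \(|t - \frac 12| \leq \tau\) the event implies \(\cos 2 \pi \eta \leq -\cos 4 \pi \tau\). Its probability is then at most \((1 + \cos 4 \pi \tau)^{-1}\), and this is less than \(\frac 35\) for large \(d_0\).
\end{proof}

Let the free product \(B * B\) of two copies of the additive group act on \(B^2\) by
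\[x_+(p)(\mu, \lambda) = (\mu + p \lambda, \lambda), \quad x_-(p)(\mu, \lambda) = (\mu, \lambda + p \mu),\]
and put \(H = (B * B) \ltimes B^2\). The \textit{norm} of an integer polynomial is the sum of the absolute values of its coefficients. Let \(\Omega \subseteq B\) be the set of homogeneous polynomials of all degrees \(d \geq 1\) and of norm at most \((\theta / 2)^d\). Positive definite functions below take the value \(1\) at the identity.

\begin{lemma} \label{relative}
If positive definite functions \(\phi_k\) on \(H\) converge to \(1\) pointwise, then they converge uniformly on \(0 \times \Omega\).
\end{lemma}
\begin{proof}
The restriction of \(\phi_k\) to \(B^2\) is the Fourier transform of a probability measure \(\mu_k\) on the pairs \(\chi = (\chi_1, \chi_2)\) of characters. These measures converge weakly to the point mass at \(0\). Also, \(\|g \mu_k - \mu_k\| \to 0\) in total variation for any \(g \in B * B\), since the corresponding cyclic vectors are almost invariant.

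Put \(\ell(\chi) = \min(\ell(\chi_1), \ell(\chi_2))\). If \(\ell(\chi) = \infty\), then \(|\chi_2(a)| \leq 2^{-d}\) for all \(a \in \Omega\) of degree \(d\). The set \(\Omega\) has finitely many elements of each degree. So it suffices to show that \(\mu_k\{\ell < \infty\} \to 0\). By the weak convergence \(\mu_k\{\ell \leq d_0\} \to 0\), and it remains to consider \(X = \{d_0 < \ell < \infty\}\).

Let \(\nu\) be the distribution of \(x_\pm(p)\) with a uniformly random sign. It is symmetric and has finite support. Take \(\chi \in X\), say, with \(\ell(\chi) = \ell(\chi_2)\). For one sign the new pair is \((\chi_1 \pm \chi_2 p, \chi_2)\). Then \(\ell\) does not increase, and by lemma \ref{random} it decreases with probability at least \(\frac 9{10}\). For the other sign the new pair is \((\chi_1, \chi_2 \pm \chi_1 p)\), and \(\ell\) increases with probability at most \(\frac 35\). The map \((\chi, g) \mapsto (g \chi, g^{-1})\) preserves \(\mu_k \times \nu\) up to \(o(1)\). Therefore
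\begin{align*}
\tfrac 9{20}\, \mu_k(X) &\leq (\mu_k \times \nu)\{\ell(g \chi) < \ell(\chi) < \infty\} \\
&= (\mu_k \times \nu)\{\ell(\chi) < \ell(g \chi) < \infty\} + o(1) \leq \tfrac 3{10}\, \mu_k(X) + o(1),
\end{align*}
and \(\mu_k(X) \to 0\).
\end{proof}

By a \textit{cocycle} of a group we mean a map \(b\) to the space of a unitary representation \(\pi\) such that \(b(gh) = b(g) + \pi(g)\, b(h)\). The function \(\|b(g)\|\) is subadditive and symmetric. The next proof uses the trick from Serre's theorem on central extensions \cite[theorem 1.7.11]{bhv}.

\begin{lemma} \label{central}
Let \(\widetilde H\) be a countable group, \(C \leq \widetilde H\) be a central subgroup, and \(H \to \widetilde H / C\) be a surjective homomorphism. Denote by \(\widetilde \Omega \subseteq \widetilde H\) the preimage of the image of \(0 \times \Omega\). Then for any \(g \in \widetilde H\) every cocycle \(b\) of \(\widetilde H\) is bounded on \(\{[g, h] \mid h \in \widetilde \Omega\}\).
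\end{lemma}
\begin{proof}
The functions \(\phi_k = \exp(-\|b\|^2 / k)\) are positive definite by Schoenberg's theorem and converge to \(1\) pointwise. By Choquet's theorem \(\phi_k = \int \phi\, d \lambda_k(\phi)\) for probability measures \(\lambda_k\) on the set of extreme positive definite functions. In an irreducible representation \(C\) acts by scalars. So \(\phi'_k = \int |\phi|^2\, d \lambda_k(\phi)\) is a positive definite function on \(\widetilde H / C\), and \(1 \geq \phi'_k \geq \phi_k^2\). By lemma \ref{relative}, \(\phi'_k \to 1\) uniformly on \(\widetilde \Omega\).

Let \(\phi(x) = \langle \pi(x) \xi, \xi \rangle\) for a unit vector \(\xi\). For any \(x\) there is a scalar \(c\) with \(|c| = 1\) and \(\|c\, \pi(x) \xi - \xi\|^2 \leq 2 (1 - |\phi(x)|^2)\). Scalars cancel in commutators, so
\[\|\pi([g, h]) \xi - \xi\|^2 \leq 16 \bigl(2 - |\phi(g)|^2 - |\phi(h)|^2\bigr).\]
After integration we get \(1 - \phi_k([g, h]) \leq 8 (2 - \phi'_k(g) - \phi'_k(h))\). Thus for some \(k\) we have \(\phi_k([g, h]) \geq \frac 12\) for all \(h \in \widetilde \Omega\).
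\end{proof}

\section{Tempered colocalizations}

Fix a finite set of generators of the ring \(K\). Denote by \(K_{\leq n}\) the set of values at these generators of all integer polynomials of degree at most \(n\) and of norm at most \(2^n\). These sets exhaust \(K\), and
\[K_{\leq n} K_{\leq n'} \subseteq K_{\leq n + n'}, \quad K_{\leq n} + K_{\leq n} \subseteq K_{\leq n + 1}.\]
Below we identify two sequences if they coincide for large indices. A sequence \((\lambda_n)\) in \(K\) is \textit{moderate} if \(\lambda_n \in K_{\leq Cn}\) for some \(C\) and all large \(n\). Moderate sequences form a \(K\)-algebra. The \textit{tempered colocalization} of \(K\) at \(s\) is its ideal
\[I_s = \bigl\{(s^{\lfloor \eps n \rfloor} \mu_n) \mid \eps > 0 \text{ and } (\mu_n) \text{ is moderate}\bigr\}.\]
Multiplication by \(s\) is bijective on \(I_s\), so \(I_s\) is a \(K_s\)-module.

\begin{lemma} \label{squares}
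The \(K\)-module \(I_s\) is generated by the squares of its elements.
\end{lemma}
\begin{proof}
Every element of \(I_s\) is a product of two elements of \(I_s\). So the submodule generated by the squares contains \(2 I_s\), because \(2 \lambda \mu = (\lambda + \mu)^2 - \lambda^2 - \mu^2\). Any integer polynomial \(P\) may be written as \(\sum_w w P_w^2 + 2 P'\), where \(w\) runs over the square-free monomials and \(P_w\) have coefficients \(0\) and \(1\). The degrees of \(P_w\) and \(P'\) do not exceed \(\deg P\), and their norms are bounded by a polynomial in the norm of \(P\). Hence any moderate sequence is \(\sum_w w \mu_w^2 + 2 \mu'\) with moderate \(\mu_w\) and \(\mu'\). It remains to multiply this by \(s^{2 \lfloor \eps n \rfloor}\).
\end{proof}

Fix a cocycle \(b\) of \(\elem_G(K)\). A sequence \((g_n)\) in this group is \textit{bounded} if \(\|b(g_n)\|\) is bounded. Bounded sequences form a group containing the constant ones. For \(\alpha \in \Phi_i\) and \(u \in I_{s_i} \otimes_K V_\alpha\) the element \(x_\alpha(u)\) is a well defined sequence in \(\elem_G(K)\).

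\begin{lemma} \label{tempered}
Let \(\kappa \in K\), \(\rho = \kappa^2 - \kappa\), and \(\alpha \in \Phi_i\). Then \(x_\alpha(\rho^2 u)\) is bounded for all \(u \in I_{s_i} \otimes_K V_\alpha\).
\end{lemma}
\begin{proof}
We write \(s\) and \(I\) for \(s_i\) and \(I_{s_i}\). Call a vector of \(\g_\delta\) \textit{deep} if it lies in \(s^{N_1} V_\delta\), so the corresponding root element is in \(\elem_G(K)\). Any vector becomes deep after multiplication by a power of \(s\), and \(s\) is invertible on \(I\). Modulo the claim for \(2 \alpha\), it suffices to consider the parameters \(\rho^2 \lambda u\) with \(\lambda \in I\) and \(u \in \g_\alpha\).

First suppose that \(\alpha = \beta + \gamma\), the roots in \(\Z \beta + \Z \gamma\) form a system of type \(\mathsf A_2\) or \(\mathsf B_2\) with the base \((\beta, \gamma)\), and \(\beta\) is long in this system. Take \(u \in \g_\alpha\). By lemma \ref{weyl} there are \(e \in \g_\beta\), \(e' \in \g_{-\beta}\), and \(v \in \g_\gamma\) such that \(f_{11}(e, v) = u\) and \(f_{11}(e', u) = v\). Choose \(D \geq N_1\) such that \(s^D e\), \(s^D e'\), \(s^D u\), \(s^D v\) are deep. We claim that
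\[h(c, \lambda) = [x_\beta(c e), x_\gamma(\lambda v)] = x_\alpha(c \lambda u)\, x_{\alpha + \gamma}\bigl(c \lambda^2 f_{12}(e, v)\bigr)\]
is bounded for all \(c \in s^D K\) and \(\lambda \in I\).

Indeed, there is an integer \(C\) such that for large \(n\) we have \(\lambda_n \in s^{Dd} K_{\leq Cd}\) for some \(d = d(n) \geq 1\). Let \(\iota \colon B \to s^D K\) be the ring homomorphism sending the variables to \(c\) and to all \(s^D w\), where \(w\) runs over the monomials of degree at most \(C\) in the generators of \(K\). A monomial of degree at most \(Cd\) is a product of \(d\) such monomials. So \(\lambda_n \in \iota(\Omega)\) for large \(n\), where \(\theta = 2^{C + 1}\). Let \(\widetilde H \leq \elem_G(K)\) be generated by
\[x_\beta(\iota(p) e), \quad x_{-\beta}(\iota(p) e'), \quad x_\alpha(\iota(p) u), \quad x_\gamma(\iota(p) v)\]
for \(p \in B\). Its intersection with \(x_{\alpha + \gamma}(\g_{\alpha + \gamma})\) inside \(G(K_s)\) is central, and it is trivial in the case \(\mathsf A_2\). By the commutator formula, modulo this intersection the four families satisfy the defining relations between \(x_+(p)\), \(x_-(p)\), \((p, 0)\), and \((0, p)\) in \(H\). So the claim follows from lemma \ref{central}.

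Now every root lies in a plane meeting \(\Phi_i\) in a system of type \(\mathsf A_2\), \(\mathsf B_2\), \(\mathsf{BC}_2\), or \(\mathsf G_2\). The roots of \(\mathsf{BC}_2\) that are not ultrashort form a system of type \(\mathsf B_2\). We consider the following cases in turn. In the last three of them \(e\) is given by lemma \ref{weyl}, \(v\) runs over deep constant vectors, and \(\lambda \in I\).
\begin{itemize}
\item Let \(\alpha\) be a root of \(\mathsf A_2\) or a long root of \(\mathsf G_2\). Then \(x_\alpha(\lambda u) = h(s^D, s^{-D} \lambda)\) is bounded.

\item Let \(\alpha\) be a short root of \(\mathsf B_2\). Then \(h(c \kappa^2, \lambda)\, h(c, \kappa \lambda)^{-1} = x_\alpha(c \rho \lambda u)\). Taking \(c = s^D\) we see that all \(x_\alpha(\rho \lambda u)\) are bounded.

\item Let \(\alpha = 2 \beta + \gamma\) be a long root of \(\mathsf B_2\), where \(\beta\) is short and \(\gamma\) is long. In the formula
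\[[x_\beta(\rho \lambda e), x_\gamma(v)] = x_{\beta + \gamma}\bigl(\rho \lambda f_{11}(e, v)\bigr)\, x_\alpha\bigl(\rho^2 \lambda^2 f_{21}(e, v)\bigr)\]
the left hand side and the first factor are bounded by the previous case. Since \(f_{21}(e, -)\) is bijective, \(x_\alpha(\rho^2 \lambda^2 u)\) is bounded for all \(u \in \g_\alpha\). It remains to apply lemma \ref{squares}.

\item Let \(\alpha = \beta + \gamma\) be an ultrashort root of \(\mathsf{BC}_2\) with the base \((\beta, \gamma)\), where \(\gamma\) is ultrashort. The commutator \([x_\beta(\rho^2 \lambda e), x_\gamma(v)]\) is bounded. It is the product of \(x_\alpha(\rho^2 \lambda f_{11}(e, v))\) and of elements with the roots \(\beta + 2 \gamma\) and \(2 \alpha\). The latter are bounded by the two previous cases, and \(f_{11}(e, -)\) is bijective.

\item Let \(\alpha = \beta + \gamma\) be a short root of \(\mathsf G_2\) with the base \((\beta, \gamma)\), where \(\beta\) is long. The commutator \(k(\lambda, v) = [x_\beta(\lambda e), x_\gamma(v)]\) is bounded by the first case. The root elements with the long roots \(\beta + 3 \gamma\), \(2 \beta + 3 \gamma\) and parameters in \(I\) are also bounded. Modulo them \(k(\lambda, v)\) equals the product of the commuting factors \(x_\alpha(\lambda f_{11}(e, v))\) and \(x_{\beta + 2 \gamma}(\lambda f_{12}(e, v))\). So modulo them
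\[k(\kappa^2 \lambda, v)\, k(\lambda, \kappa v)^{-1} \equiv x_\alpha\bigl(\rho \lambda f_{11}(e, v)\bigr),\]
and \(f_{11}(e, -)\) is again bijective. \qedhere
\end{itemize}
\end{proof}

\begin{theorem} \label{root-bound}
Every cocycle of \(\elem_G(K)\) is bounded on all local root subgroups \(U_\alpha\).
\end{theorem}
\begin{proof}
Let \(\alpha \in \Phi_i\). We may assume that the claim holds for \(2 \alpha\). The elements \(r_{jn}\) in (\ref{cosheaf}) may be chosen so that all sequences \((r_{jn})_n\) are moderate. To see this, raise a fixed identity \(\sum_j a_j s_j = 1\) to the power \(r (N_1 + Mn)\). Each term of the expansion is divisible by some \(s_j^{N_1 + Mn}\).

Let \(\rho = \kappa^2 - \kappa\) for some \(\kappa \in K\), and suppose that the cocycle is unbounded on \(x_\alpha(s_i^{N_1} \rho^{2M} V_\alpha)\). Then \(x_\alpha(s_i^{N_1} \rho^{2M} v_n)\) is unbounded for some sequence \((v_n)\) in \(V_\alpha\). Inserting zeros into this sequence we may assume that the coordinates of \(v_n\) lie in \(K_{\leq n}\). Apply (\ref{cosheaf}) to its \(n\)-th term with the same \(n\), \(g = 1\), and \(\tau = \rho^2\). A fixed polynomial in moderate sequences is moderate. So the parameters
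\[s_j^{N_0 + n} \rho^2\, p_{jk}(1, r_{jn} v_n, \rho^2 s_j^n)\]
form elements of \(\rho^2 I_{s_j} \otimes_K V_{\beta_{jk}}\). By lemma \ref{tempered} all factors in (\ref{cosheaf}) are bounded, a contradiction.

Now let \(\kappa\) run over \(-1\) and the generators of \(K\). The quotient of \(K\) by the corresponding elements \(\rho\) is an \(\mathbb F_2\)-algebra generated by finitely many idempotents, so it is finite. Hence the ideal generated by the elements \(\rho^{2M}\) also has finite index. It follows that \(U_\alpha\) is contained in the product of a finite set, finitely many sets \(x_\alpha(s_i^{N_1} \rho^{2M} V_\alpha)\), and \(U_{2 \alpha}\).
\end{proof}

\section{Property (T)}

Recall that by Shalom's theorem \cite[theorem 6.1]{shalom-rigidity} a finitely generated group without property (T) has a unitary representation with non-zero reduced first cohomology. Let \(\mu\) be a symmetric probability measure whose support is a finite generating set. A cocycle orthogonal to all coboundaries with respect to the norm \((\sum_h \mu(h) \|b(h)\|^2)^{1/2}\) satisfies \(\sum_h \mu(h)\, b(h) = 0\). So such a group has a non-zero cocycle with this property, called \textit{harmonic}, see also \cite{ozawa-gromov}.

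\begin{theorem} \label{criterion}
Let \(\Gamma\) be a countable group generated by subgroups \(U_1, \ldots, U_m\), and put \(S = \bigcup_i U_i\). Suppose that every cocycle of \(\Gamma\) is bounded on \(S\) and that there is \(L\) such that \(g S g^{-1} \subseteq S^L\) for all \(g \in \Gamma\). Then \(\Gamma\) has property (T).
\end{theorem}
\begin{proof}
Write \(\Gamma\) as an increasing union of finitely generated subgroups \(\Gamma_n\). The cocycle \(g \mapsto (\delta_{g \Gamma_n} - \delta_{\Gamma_n})_n\) with values in \(\bigoplus_n \ell^2(\Gamma / \Gamma_n)\) is bounded on \(S\). So \(S \subseteq \Gamma_n\) for some \(n\), and \(\Gamma\) is finitely generated. It remains to show that any harmonic cocycle \(b\) vanishes.

Let \(\pi\) be the corresponding representation and \(P_i\) be the orthogonal projection onto the \(U_i\)-invariant vectors. Put
\[Q(v) = \sum_{i = 1}^m \|v - P_i v\|^2, \quad D(v) = \sup_{x \in S} \|\pi(x) v - v\|.\]
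Since \(P_i v\) lies in the closed convex hull of the \(U_i\)-orbit of \(v\), we have \(\frac 14 D^2 \leq Q \leq m D^2\). By the second assumption \(D(v) \leq L\, D(\pi(g) v)\) for all \(g\). Hence
\[Q(\pi(g) v) \geq c\, Q(v), \quad c = (4 m L^2)^{-1}.\]
On the other hand, let \(\|b\| \leq C\) on \(S\). The identity \(xg = g (g^{-1} x g)\) gives
\[\pi(x)\, b(g) - b(g) = \pi(g)\, b(g^{-1} x g) - b(x).\]
So \(D(b(g)) \leq (L + 1) C\), and \(Q(b(g))\) is bounded on \(\Gamma\).

The form \(Q\) is quadratic and \(b\) is harmonic, so for any \(g\)
\begin{align*}
\sum_h \mu(h)\, Q(b(gh)) &= Q(b(g)) + \sum_h \mu(h)\, Q\bigl(\pi(g)\, b(h)\bigr) \\
&\geq Q(b(g)) + c \sum_h \mu(h)\, Q(b(h)).
\end{align*}
Taking the supremum over \(g\) we get \(Q(b(h)) = 0\) for all \(h\) in the support of \(\mu\). Thus these vectors \(b(h)\) are \(\Gamma\)-invariant, and \(b\) is a homomorphism to the additive group of a Hilbert space. It is bounded on the subgroups \(U_i\), so it vanishes on them. Hence \(b = 0\).
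\end{proof}

\begin{theorem} \label{main}
Let \(K\) be a finitely generated unital commutative ring and \(G\) be a reductive group scheme over \(K\) of local isotropic rank at least \(2\). Then \(\elem_G(K)\) has Kazhdan's property (T), and in particular it is finitely generated. The group \(G(K)\) has property (T) if and only if \(\mathrm K_1^G(K) = G(K) / \elem_G(K)\) has it.
\end{theorem}
\begin{proof}
By theorems \ref{normality} and \ref{root-bound}, the local root subgroups satisfy the assumptions of theorem \ref{criterion}. The last claim holds because property (T) passes to quotients and extensions \cite[\S1.3, \S1.7]{bhv}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bhv}
B.~Bekka, P.~de~la Harpe, and A.~Valette.
\newblock {\em Kazhdan's property (T)}.
\newblock Cambridge University Press, Cambridge, 2008.

\bibitem{cornulier}
Y.~de~Cornulier.
\newblock Relative {K}azhdan property.
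\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 39:301--333, 2006.

\bibitem{ej}
M.~Ershov and A.~Jaikin-Zapirain.
\newblock Property ({T}) for noncommutative universal lattices.
\newblock {\em Invent. Math.}, 179:303--347, 2010.

\bibitem{ejk}
M.~Ershov, A.~Jaikin-Zapirain, and M.~Kassabov.
\newblock Property ({T}) for groups graded by root systems.
\newblock {\em Mem. Amer. Math. Soc.}, 249(1186), 2017.

\bibitem{kassabov}
M.~Kassabov.
\newblock Universal lattices and unbounded rank expanders.
\newblock {\em Invent. Math.}, 170:297--326, 2007.

\bibitem{kazhdan}
D.~Kazhdan.
\newblock Connection of the dual space of a group with the structure of its closed subgroups.
\newblock {\em Funct. Anal. Appl.}, 1:63--65, 1967.

\bibitem{mimura}
M.~Mimura.
\newblock Superintrinsic synthesis in fixed point properties, 2015.
\newblock Preprint, arXiv:1505.06728.

\bibitem{ozawa-gromov}
N.~Ozawa.
\newblock A functional analysis proof of {G}romov's polynomial growth theorem.
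\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 51:549--556, 2018.

\bibitem{ozawa-rng}
N.~Ozawa.
\newblock A substitute for {K}azhdan's property ({T}) for universal nonlattices.
\newblock {\em Anal. PDE}, 17, 2024.

\bibitem{petrov-stavrova}
V.~Petrov and A.~Stavrova.
\newblock Elementary subgroups of isotropic reductive groups.
\newblock {\em St. Petersburg Math. J.}, 20(4):625--644, 2009.

\bibitem{shalom-bg}
Y.~Shalom.
\newblock Bounded generation and {K}azhdan's property ({T}).
\newblock {\em Publ. Math. IH\'ES}, 90:145--168, 1999.

\bibitem{shalom-rigidity}
Y.~Shalom.
\newblock Rigidity of commensurators and irreducible lattices.
\newblock {\em Invent. Math.}, 141:1--54, 2000.

\bibitem{algebraization}
Y.~Shalom.
\newblock The algebraization of {K}azhdan's property ({T}).
\newblock In {\em International Congress of Mathematicians, vol. II}, pages 1283--1310. Eur. Math. Soc., Z\"urich, 2006.

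\bibitem{stepanov}
A.~Stepanov.
\newblock Structure of {C}hevalley groups over rings via universal localization.
\newblock {\em J. Algebra}, 450:522--548, 2016.

\bibitem{vaserstein}
L.~Vaserstein.
\newblock Bounded reduction of invertible matrices over polynomial rings by addition operations, 2006.
\newblock Preprint.

\bibitem{cosheaves}
E.~Voronetsky.
\newblock Cosheaves of {S}teinberg pro-groups, 2023.
\newblock Preprint.

\bibitem{iso-elem}
E.~Voronetsky.
\newblock Locally isotropic elementary groups, 2023.
\newblock Preprint.

\bibitem{iso-st}
E.~Voronetsky.
\newblock Locally isotropic {S}teinberg groups {I}. {C}entrality of the $\mathrm K_2$-functor, 2024.
\newblock Preprint, arXiv:2410.14039.

\end{thebibliography}

\end{document}
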